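\documentclass{article}
\usepackage{amssymb,amsthm,mathtools,enumerate,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}^{\mathrm{LT}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Ai}{\mathrm{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

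\title{A universal lower tail field of the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We condition the KPZ fixed point to have a very negative value $-L$ at one point, and magnify it near that point by factors of order $L^2$, $L^4$ and $L^6$ in height, space and time. We prove that it converges to a continuous random field on $\R^2$, which we call the lower tail field. The limit is the same for every deterministic initial condition growing at most like $\gamma x^2$ with $\gamma<1$, and for Brownian initial conditions. At the conditioning time its distribution functions are Fredholm determinants built from the hard edge Bessel kernel, and it grows like $3|x|^{2/3}$ with Tracy--Widom fluctuations. Its space-time law comes from a new infinite invariant measure of the KPZ fixed point. The proof rests on a positivity property of the resolvent of the KPZ fixed point kernel. Together with the KP equation, this gives lower tail asymptotics which are uniform in the initial condition.
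\end{abstract}

\section{Introduction}
\subsection{Background and motivation}

Let $\cL$ be the directed landscape \cite{DOV}. The KPZ fixed point \cite{MQR} with initial condition $\fh_0$ can be realized, by \cite{NQR}, as
\begin{equation}\label{eq:var}
\fh(x,t)=\sup_{y\in\R}\{\fh_0(y)+\cL(y,0;x,t)\}.
\end{equation}
We ask what this field looks like near a point at which it takes an extreme value.

For extremely high values a great deal is known. With the narrow wedge initial condition, the conditional fluctuations before and after the high point were found in \cite{LW,NZ}. Liu and Zhang \cite{LZ} proved that, given $\fh(0,1)\ge L$, the field in a window of height $L^{-1/2}$, width $L^{-1}$ and duration $L^{-3/2}$ converges in finite-dimensional distributions to a limit which they called the upper tail field. They conjectured that this limit does not depend on the initial condition. See \cite{GH,GHZ,DDV,LMT,LLY} for further results on the upper tail.

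Liu and Zhang also raised the question of the limit given $\fh(0,1)\le -L$, and listed it as open \cite[Section 1.1]{LZ}. The two tails have different natures. One good path is enough to produce a high value, and the upper tail asymptotics come from the first term of a Fredholm series. A low value requires every path to be bad. Its probability is of order $e^{-cL^3}$, where even the constant $c$ depends on the initial condition, and no finite part of the series dominates. Precise one-point asymptotics are known for special initial conditions through the Painlev\'e II equation \cite{BBD}. Quastel and Remenik \cite{QR} suggested that the KP equation could be used for other initial conditions, and Quastel and Rodriguez \cite{QRo} recently obtained the leading cubic term in this way for parabolic and asymptotically quadratic profiles. For the KPZ equation there are lower tail bounds for general initial data \cite{CG} and a limit shape in the weak noise theory \cite{LT}. To our knowledge, the local limit of the field at a conditioned low point has not been found for any initial condition.

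In this paper we find this limit, and we show that it does not depend on the initial condition. This gives the lower tail counterparts of both the main theorem and the conjecture of \cite{LZ}.

\subsection{Main results}

We call an initial condition \emph{admissible} in either of the following cases.
\begin{enumerate}[(i)]
\item $\fh_0:\R\to[-\infty,\infty)$ is deterministic, upper semicontinuous, not identically $-\infty$, and $\fh_0(y)\le A+\gamma y^2$ for some $A>0$ and $\gamma\in(0,1)$.
\item $\fh_0$ is a two-sided Brownian motion, with any drift and diffusivity, which vanishes at $0$ and is independent of $\cL$.
\end{enumerate}
The value $\gamma=1$ cannot be allowed, since $\fh(0,1)=\infty$ when $\fh_0(y)=y^2$. We will see that $F(r)=\prob(\fh(0,1)\le r)$ is positive and log-concave. Let $\kappa_L$ be the right derivative of $\log F$ at $-L$, and set
\begin{equation}
\HH_L(\alpha,\tau)=\kappa_L\left(\fh(\alpha\kappa_L^{-2},1+\tau\kappa_L^{-3})+L\right).
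\end{equation}
The lower tail field $\cH$ is a random continuous function on $\R^2$, defined in Section \ref{sec:def} without reference to an initial condition. We write $\cH_0=\cH-\cH(0,0)$.

\begin{thm}\label{thm:main}
Let $\fh_0$ be admissible. As $L\to\infty$, the ratio $\kappa_L/L^2$ stays between two positive constants, and the following hold.
\begin{enumerate}[(a)]
\item Given $\fh(0,1)\le -L$, the field $\HH_L$ converges in law to $\cH$, in the topology of uniform convergence on compact subsets of $\R^2$.
\item Given $\fh(0,1)=-L$, the field $\HH_L$ converges to $\cH_0$ in finite-dimensional distributions. The conditional distribution functions are defined by conditioning on $\fh(0,1)\in(-L,-L+\epsilon]$ and letting $\epsilon\downarrow0$.
\end{enumerate}
\end{thm}

\begin{rmk}
The initial condition enters only through the number $\kappa_L$. By the Tracy--Widom tail asymptotics \cite{BBD} and concavity, $\kappa_L\sim L^2/4$ for the narrow wedge and $\kappa_L\sim L^2/2$ for the flat initial condition.
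\end{rmk}

The limit is described by the hard edge Bessel kernel, which we regard as an entire function:
\begin{equation}\label{eq:Bessel}
\cB(u,v)=\int_0^1 I_0(2\sqrt{su})\,I_0(2\sqrt{sv})\,\rd s=\sum_{j,k\ge0}\frac{u^jv^k}{(j!\,k!)^2(j+k+1)}.
\end{equation}

\begin{prop}\label{prop:properties}
The lower tail field has the following properties.
\begin{enumerate}[(a)]
\item $-\cH(0,0)$ is exponential with mean $1$, and it is independent of $\cH_0$.
\item The distribution functions of $\cH(\cdot,0)$ are the Fredholm determinants $\rD[\cB]$ of Definition \ref{def:D}. At positive times, $\cH$ is the KPZ fixed point started from $\cH(\cdot,0)$.
\item The measure $\bQ=\int_\R e^b\,\mathrm{Law}(b+\cH_0)\,\rd b$ is invariant under all translations of $\R^2$ and under $\alpha\mapsto-\alpha$. Its fixed-time marginal is an invariant measure of the KPZ fixed point.
\item $\prob(\cH(\alpha,\tau)\le\beta)=e^\beta\,\prob(\cH(-\alpha,-\tau)\le-\beta)$ for all $\alpha,\tau,\beta\in\R$.
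\end{enumerate}
\end{prop}

At time zero the upper tail field is a Brownian motion with a tent-shaped drift \cite{LZ}. The lower tail field has a different large scale behavior.

\begin{prop}\label{prop:large}
As $|\alpha|\to\infty$,
\[
\frac{\cH(\alpha,0)-3|\alpha|^{2/3}}{3^{1/3}|\alpha|^{4/9}}
\]
converges in law to the GUE Tracy--Widom distribution.
\end{prop}

\begin{rmk}
The extremal invariant probability measures of the KPZ fixed point, recentered at the origin, are the Brownian motions with drift \cite{DS}. The invariant measure in Proposition \ref{prop:properties}(c) has infinite mass and involves no recentering, so it falls outside that classification.
\end{rmk}

\subsection{A uniform lower tail estimate for the resolvent}

For $S\ge1$, let $\cC(S)$ be the set of initial conditions $\fg$ which equal $-\infty$ except at finitely many points $y_1<\dots<y_n$ of $[-S,S]$, $n\ge1$, where they take real values $g_i\le S^2$. We will approximate $\fh_0+L$ by an element of $\cC(S)$ with $S$ of order $\sqrt L$, so that the conditioning level becomes $0$.

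For such an initial condition, $\prob(\fh(0,1)\le r)=\det(I-K)_{L^2(r,\infty)}$ with an entire kernel $K$, recalled in Section \ref{sec:formula}. Let $R$ be the resolvent kernel, that is, the entire solution of
\begin{equation}\label{eq:resolvent}
R=K+K*R,\qquad (K*R)(u,v):=\int_0^\infty K(u,w)R(w,v)\,\rd w .
\end{equation}
The number $\kappa=R(0,0)$ is the logarithmic derivative of the determinant at $r=0$.

\begin{prop}\label{prop:main}
There are absolute constants $C,S_0$ such that for all $S\ge S_0$ and $\fg\in\cC(S)$ we have $0\le\kappa\le CS^4$ and
\[
|R(u,v)-\kappa\cB(\kappa u,\kappa v)|\le CS^{4-1/3}\exp\left(C|S^4u|^{3/2}+C|S^4v|^{3/2}\right),\qquad u,v\in\mathbb C.
\]
\end{prop}

For one narrow wedge at the origin, $R$ is the correlation kernel of the Airy point process conditioned to stay below a level. That kernel has a Painlev\'e II description \cite{CK}, and the Bessel kernel is the expected hard edge limit. The point of Proposition \ref{prop:main} is that it holds for arbitrary $\fg$, with constants independent of $n$.

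\subsection{Strategies and structure of the proofs}

We do not use multi-time formulas or Riemann--Hilbert analysis. The first step is to show that $R$ is nonnegative on $[0,\infty)^2$ and increasing in $\fg$. This comes from the total positivity of Karlin--McGregor determinants. Now $R(0,\cdot)$ solves a linear equation from the Lax pair of the KP equation, and monotonicity allows us to control the spatial derivative in this equation by the height derivative. What remains is a Volterra inequality, and the Bessel kernel solves the corresponding equality. To turn the inequality into an asymptotic formula we must know that $\kappa$ varies slowly with the conditioning level. We deduce this from the KP equation itself and an estimate on regularity in time. Finally, the maximum principle carries the asymptotics from real to complex arguments.

The resolvent determines the conditional law of $\fh$ at a fixed time. To reach space-time convergence, we divide $\prob$ by $F(-L)$ instead of conditioning. This preserves the Markov property, so the fixed-time limit determines the whole field.

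The field is defined in Section \ref{sec:def}. Proposition \ref{prop:main} is proved in Section \ref{sec:prop}, and Theorem \ref{thm:main} in Section \ref{sec:thm}. Sections \ref{sec:large} and \ref{sec:properties} contain the proofs of Propositions \ref{prop:large} and \ref{prop:properties}.

\section{The function $\rD$ and the lower tail field $\cH$}\label{sec:def}
\subsection{Definition of $\rD$}

For an entire function $X$ on $\mathbb C^2$ and $\lambda>0$, put
\[
\|X\|=\sup_{u,v\in\mathbb C}|X(u,v)|e^{-|u|^{5/3}-|v|^{5/3}},\qquad X^{[\lambda]}(u,v)=\lambda^{-1}X(u/\lambda,v/\lambda).
\]
Note that $|\cB(u,v)|\le e^{2\sqrt{|u|}+2\sqrt{|v|}}$. Let $p_x$ be the centered Gaussian density of variance $2x$, and let $Z$ be a standard normal variable. Define
\[
T_xf(u)=\begin{dcases}\int_{-\infty}^0p_x(u-w)f(w)\,\rd w,&x>0,\\ \E f(u+\ii\sqrt{2|x|}Z),&x<0,\end{dcases}
\]
and, for nonzero $x,x'$,
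\[
P_{x,x'}(u,v)=\begin{dcases}\int_{-\infty}^0p_{-x}(u-w)p_{x'}(w-v)\,\rd w,&x<0<x',\\ p_{x'-x}(u-v),&x<x',\ xx'>0,\\ 0,&x\ge x'.\end{dcases}
\]

\begin{defn}\label{def:D}
Let $\|X\|<\infty$, let $x_1,\dots,x_m$ be distinct nonzero real numbers, and let $a_1,\dots,a_m\in\R$. Then $\rD[X](\mathbf x;\mathbf a)$ is the Fredholm series $\det(I-M)$ on $\bigcup_i\{x_i\}\times(a_i,\infty)$, with kernel
\[
M(x,u;x',v)=-P_{x,x'}(u,v)+(T_{-x}\otimes T_{x'})X(u,v).
\]
\end{defn}

A change of variables gives $\rD[X](\mathbf x;\mathbf a)=\rD[X^{[\lambda]}](\lambda^2\mathbf x;\lambda\mathbf a)$.

\begin{lm}\label{lm:D}
The series converges absolutely, and it is continuous in $\mathbf a$ and in $X$ for the norm $\|\cdot\|$. If $m=1$, $\|X\|\le M_0$, $0<|x|\le d$ and $\delta\ge0$, then
\begin{equation}\label{eq:twopoint}
|1-\rD[X](x;\delta)|\le C_{M_0,d}\,e^{-\delta^2/(5|x|)}.
\end{equation}
\end{lm}

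\begin{proof}
Suppose that $|f(u)|\le e^{|u|^{5/3}}$ on $\mathbb C$ and $0<x\le d$. For real $u$ bounded below,
\begin{equation}\label{eq:Tbounds}
|T_xf(u)|\le C_de^{-u_+^2/(4x)},\qquad |T_{-x}f(u)|\le C_de^{2|u|^{5/3}}.
\end{equation}
Multiply $M$ by $\exp(-u_+^{7/4}/x+v_+^{7/4}/x')$, which changes no term of the series. By \eqref{eq:Tbounds}, the part containing $X$ is then at most $C\|X\|e^{-u-v}$. The part containing $P_{x,x'}$ is at most $Ce^{-u-v}$. Indeed, for $x<0<x'$ the kernel $P_{x,x'}$ has Gaussian decay in both variables. For $x<x'$ of the same sign, we use $1/x>1/x'$ when $u/v$ is close to $1$, and the Gaussian factor otherwise. Hadamard's inequality gives the first claim.

For $m=1$, it bounds $|1-\rD|$ by $\sum_{k\ge1}k^{k/2}\vartheta^k/k!$, where
\[
\vartheta=M_0C_d^2\int_\delta^\infty e^{2u^{5/3}-u^2/(4|x|)}\,\rd u\le C_{M_0,d}\,e^{-\delta^2/(5|x|)}.\qedhere
\]
\end{proof}

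\subsection{Definition of the lower tail field $\cH$}

The next proposition contains the consistency statements needed for the definition. It is proved in Section \ref{sec:finite}, by an argument which does not presuppose the field. Spaces of continuous functions carry the topology of locally uniform convergence.

\begin{prop}\label{prop:consistency}
\begin{enumerate}[(a)]
\item There is a continuous process $\fB$ on $\R$, unique in law, with $\prob(\fB(x_i)\le a_i,\,1\le i\le m)=\rD[\cB](\mathbf x;\mathbf a)$. For every $\epsilon>0$, almost surely $\sup_x(\fB(x)-\epsilon x^2)<\infty$.
\item There is a measure $\bq$ on $C(\R)$ whose restriction to $\{f(0)\le a\}$ is $e^a\,\mathrm{Law}(a+\fB)$ for every $a\in\R$.
\item For $s\in\R$, let $\bQ_s$ be the law under $\bq\otimes\prob$ of the field
\[
H(\alpha,\tau)=\sup_y\{f(y)+\cL(y,s;\alpha,\tau)\},\qquad \tau>s.
\]
There is a unique measure $\bQ$ on $C(\R^2)$ whose marginal on $\{\tau>s\}$ is $\bQ_s$ for every $s$. Each fixed-time marginal of $\bQ$ is $\bq$, and $\bQ(H(p)\le\beta)=e^\beta$ for all $p\in\R^2$ and $\beta\in\R$.
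\end{enumerate}
\end{prop}

\begin{defn}
The lower tail field $\cH$ is the random continuous function whose law is the restriction of $\bQ$ to $\{H(0,0)\le0\}$.
\end{defn}

By (b), adding a constant $b$ to all elements of a set multiplies its $\bq$-measure by $e^b$. The same then holds for $\bQ_s$ and $\bQ$. Consequently
\begin{equation}\label{eq:product}
\bQ=\int_\R e^b\,\mathrm{Law}(b+\cH_0)\,\rd b .
\end{equation}

\section{Proof of Proposition \ref{prop:main}}\label{sec:prop}

In this section $\fh$ starts from $\fg\in\cC(S)$, and $S$ is large. The positive constants $c,C$ are absolute unless they carry subscripts, and all error terms are uniform in $\fg$.

\subsection{Conditional probability formula of the KPZ fixed point}\label{sec:formula}

We first list the known facts that we use. Besides the continuity, symmetries, independent increments and metric composition law of $\cL$ \cite{DOV}, they are the following.

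\begin{enumerate}[(F1)]
\item For $s<t$ in a bounded interval, $|\cL(y,s;x,t)+(x-y)^2/(t-s)|\le\mathfrak C\log^2(2+|x|+|y|)$, where $\mathfrak C$ is an almost surely finite random variable \cite[Corollary 10.7]{DOV}.
\item The variables $\cL(0,0;0,1)$ and $2^{2/3}\sup_y\cL(y,0;0,1)$ have the GUE and GOE Tracy--Widom laws. Their lower tails at $-r$ are $e^{-(1+o(1))r^3/12}$ and $e^{-(1+o(1))r^3/24}$, and their upper tails at $r$ are at most $Ce^{-cr^{3/2}}$ \cite{BBD}.
\item Call an event which imposes deterministic upper bounds on a set of values of $\cL$ a \emph{barrier event}. Any two barrier events are positively correlated. The joint distribution functions of $\fh$ at finitely many space-time points are log-concave.
\end{enumerate}

For (F3), recall that $\cL$ is the limit of exponential last passage percolation \cite{DV}. Last passage times are increasing convex functions of independent weights with log-concave densities, so Harris' inequality and Pr\'ekopa's theorem apply. One passes to the limit with finitely many constraints, and then to countably many by monotone convergence. The same argument applies to $\fh_0(y)+\cL(y,0;x,t)$ when $\fh_0$ is Brownian, by adding the Gaussian increments to the list of weights. See \cite{BK} for related uses of log-concavity.

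Write $F(t,x,r)=\prob(\fh(x,t)\le r)$ and $\ell=\log F$. Comparison with the flat initial condition $S^2$ shows that $F>0$, and that $\ell\ge-CS^6$ for $t\in[\frac12,2]$ and $r\ge-2S^2$. We will often use the following \emph{recentering}. If
\begin{equation}\label{eq:domain}
t\in[\tfrac12,2],\qquad |x|\le S,\qquad r\ge-S^2,
\end{equation}
then $t^{-1/3}(\fh(x+t^{2/3}\,\cdot\,,t)-r)$ is distributed as the KPZ fixed point at time $1$ started from an element of $\cC(4S)$.

We now recall the formula of \cite{MQR}, in the form given in \cite[Section 1.1]{QR}. Let
\[
\bS_x(z)=\frac1{2\pi\ii}\int e^{\zeta^3/3+x\zeta^2+z\zeta}\,\rd\zeta=e^{2x^3/3-zx}\Ai(x^2-z),
\]
where the integral is over a vertical line with $\Re\zeta>-x$. Consider a Brownian motion of diffusivity $2$ started from $w$ at time $-S$. Let $P^{\mathrm{hit}}(w,w')\,\rd w'$ be the probability that it is at most $g_i$ at time $y_i$ for some $i$, and lies in $\rd w'$ at time $S$. Set
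\[
K(u,v)=\iint\bS_{-S}(w-u)P^{\mathrm{hit}}(w,w')\bS_{-S}(w'-v)\,\rd w\,\rd w'.
\]
Then $\prob(\fh(x_i,1)\le a_i\text{ for all }i)$ is the Fredholm determinant on $\bigcup_i\{x_i\}\times(a_i,\infty)$ of the kernel with blocks
\begin{equation}\label{eq:MQR}
-e^{(x'-x)\partial^2}\mathbf 1_{x<x'}+e^{-x\partial^2}Ke^{x'\partial^2},
\end{equation}
which is trace class after a conjugation. Here $e^{x\partial^2}\bS_y=\bS_{x+y}$. For either sign of $x$, this agrees with the formula $e^{x\partial^2}f(u)=\E f(u+\sqrt{2x}Z)$. We also use the KP equation in its bilinear form \cite[Theorem 1.1 and Remark 1.2]{QR}: the function $\ell$ is smooth, and
\begin{equation}\label{eq:KP}
\ell_{rrrr}+6\ell_{rr}^2+3\ell_{xx}+12\ell_{rt}=0.
\end{equation}

\begin{lm}\label{lm:crude}
The kernel $K$ is entire, and $|K(u,v)|\le J(u)J(v)$. Here $J(u)\le e^{CS^3+C|u|^{3/2}}$ on $\mathbb C$, and $J(u)\le e^{CS^3-c|u|^{3/2}}$ within distance $1$ of $[0,\infty)$.
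\end{lm}

\begin{proof}
The reflection principle at the level $S^2$ gives $P^{\mathrm{hit}}(w,w')\le\omega(w)\omega(w')$, where $\omega(w)=e^{-(w-S^2)_+^2/(8S)}$. Integrating over $\Re\zeta=\eta\ge2S$ gives $|\bS_{-S}(z)|\le\exp(\eta^3/3+\eta\Re z+(\Im z)^2/\eta)$. Hence
\[
J(u):=\int|\bS_{-S}(w-u)|\,\omega(w)\,\rd w\le\exp\left(C\eta^3-\eta\Re u+(\Im u)^2/\eta\right).
\]
Take $\eta=2S+\epsilon|u|^{1/2}$ with a small absolute constant $\epsilon$.
\end{proof}

Since $F>0$, the resolvent exists. The identity
\begin{equation}\label{eq:RKRK}
R=K+K*K+K*R*K
\end{equation}
shows that it is entire and that $\|R^{[\lambda]}\|<\infty$ for all $\lambda>0$.

\begin{prop}\label{prop:conditional}
$\prob(\fh(x_i,1)\le a_i,\ 1\le i\le m\mid\fh(0,1)\le0)=\rD[R](\mathbf x;\mathbf a)$.
\end{prop}

\begin{proof}
Add the point $x=0$, with level $0$, to \eqref{eq:MQR}, and take the Schur complement with respect to its block. Let $\chi=\mathbf 1_{(0,\infty)}$. The inverse of $I-K$ on $L^2(0,\infty)$ is $G=\chi+\chi R\chi$, and we have $KG=R\chi$, $GK=\chi R$ and $K+KGK=R$. With $\varepsilon=\mathbf 1_{x<0}$ and $\varepsilon'=\mathbf 1_{x'>0}$, the Schur complement replaces $K$ in \eqref{eq:MQR} by
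\[
K+(K-\varepsilon)G(K-\varepsilon')=(1-\varepsilon\chi)R(1-\varepsilon'\chi)+\varepsilon\varepsilon'\chi .
\]
The result is the kernel in Definition \ref{def:D}. Lemma \ref{lm:crude} justifies the changes in the order of integration.
\end{proof}

We next let the conditioning point vary. Put $K_{x,r}(u,v)=(e^{-x\partial^2}Ke^{x\partial^2})(r+u,r+v)$, so that $F(1,x,r)=\det(I-K_{x,r})_{L^2(0,\infty)}$. Let $R_{x,r}$ be its resolvent as in \eqref{eq:resolvent}, and write
\[
R_r=R_{0,r},\qquad\kappa(r)=R_r(0,0)=\ell_r(1,0,r).
\]
By Lemma \ref{lm:crude}, $R_r$ and its derivatives decay superexponentially as $r\to\infty$.

Set $s_i=y_i-x$, $b_i=r-g_i+s_i^2$ and $\chi_b=\mathbf 1_{(b,\infty)}$. Let $\mathcal A_s(\xi,\xi')=p_s(\xi-\xi')e^{-s(\xi+\xi')/2+s^3/12}$ be the Airy semigroup. Expand $P^{\mathrm{hit}}$ by inclusion and exclusion, and write the position of the Brownian motion at time $y_i$ as $r+s_i^2-\xi_i$. This gives
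\begin{equation}\label{eq:Airyframe}
K_{x,r}(u,v)=\sum_{j\ge1}(-1)^{j-1}\sum_{i_1<\dots<i_j}e^{s_{i_1}u-s_{i_j}v}\left\langle\Ai(\cdot+u),\chi_{b_{i_1}}\mathcal A_{s_{i_2}-s_{i_1}}\chi_{b_{i_2}}\cdots\chi_{b_{i_j}}\Ai(\cdot+v)\right\rangle .
\end{equation}
Adding $\sigma$ to every $s_i$ multiplies this kernel by $e^{\sigma(u-v)}$, which is a conjugation. Therefore, at $t=1$,
\begin{equation}\label{eq:shear}
\partial_r=\sum_i\partial_{b_i},\qquad \partial_xR_{x,r}=(v-u)R_{x,r}-2\sum_is_i\partial_{b_i}R_{x,r},\qquad \ell_x=-2\sum_is_i\partial_{b_i}\ell .
\end{equation}
Now $\partial_{b_i}\ell\ge0$, and $\ell$ is concave in $r$ with $-CS^6\le\ell\le0$ for $r\ge-2S^2$. After recentering, we obtain
\begin{equation}\label{eq:Lip}
0\le\ell_r\le CS^4,\qquad|\ell_x|\le CS^5\qquad\text{on the domain \eqref{eq:domain}.}
\end{equation}

Finally, $\rho(r,v)=R_{x,r}(0,v)$ satisfies, at $x=0$,
\begin{equation}\label{eq:Lax}
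2\rho_{rv}-\rho_{rr}=\rho_x+2\kappa'(r)\rho,\qquad\rho(r,0)=\kappa(r).
\end{equation}
This is the classical dressing equation \cite{ZS}, and we recall its derivation. We have $\partial_rK_{x,r}=(\partial_u+\partial_v)K_{x,r}$ and $\partial_xK_{x,r}=(\partial_v^2-\partial_u^2)K_{x,r}$. Differentiate \eqref{eq:resolvent} and integrate by parts. Omitting the subscripts, we get
\begin{align}
\partial_rR&=(\partial_u+\partial_v)R-R(u,0)R(0,v),\label{eq:Riccati}\\
\partial_xR&=(\partial_v^2-\partial_u^2)R+R(u,0)\,\partial_uR(0,v)-\partial_vR(u,0)\,R(0,v).\label{eq:Riccatix}
\end{align}
With $\mathcal N=\partial_r-\partial_v$, equation \eqref{eq:Riccati} gives
\[
\partial_uR(0,v)=(\mathcal N+\kappa)\rho,\qquad\partial_u^2R(0,v)=\mathcal N(\mathcal N+\kappa)\rho+\partial_uR(0,0)\rho,\qquad(\partial_u+\partial_v)R(0,0)=\kappa'+\kappa^2.
\]
Substituting these into \eqref{eq:Riccatix} at $u=0$ yields \eqref{eq:Lax}.

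\subsection{Positivity of the resolvent}

Although $K$ is built from oscillating functions, its resolvent has a sign.

\begin{prop}\label{prop:positive}
For all $s_1<\dots<s_n$, $b\in\R^n$ and $u,v\ge0$, the resolvent of the kernel \eqref{eq:Airyframe} is nonnegative at $(u,v)$, and it is nonincreasing in each $b_i$.
\end{prop}

We prove a finite-dimensional version first. It is in the spirit of the classical results on nonnegative connection coefficients of orthogonal polynomials, such as \cite{Wil}.

\begin{proof}
Let $\varphi_k$ be the orthonormal Hermite functions, so that $e^{\xi^2/4}\varphi_k(\xi)$ is a polynomial of degree $k$ with positive leading coefficient. For $\sigma>0$, Mehler's kernel is
\[
m_\sigma(\xi,\xi')=\sum_{k\ge0}e^{-k\sigma}\varphi_k(\xi)\varphi_k(\xi')=\frac{1}{\sqrt{2\pi(1-e^{-2\sigma})}}\exp\left(-\frac{(\xi-\xi')^2}{4\sinh\sigma}-\frac{\xi^2+\xi'^2}{4}\tanh\frac\sigma2\right).
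\]
It is strictly totally positive. Given $\sigma_1<\dots<\sigma_n$ and $\theta\in\R^n$, let $\bar\chi_i=\mathbf 1_{(-\infty,\theta_i]}$ and
\[
G_{kl}=e^{-k\sigma_1+l\sigma_n}\langle\varphi_k,\bar\chi_1m_{\sigma_2-\sigma_1}\bar\chi_2\cdots\bar\chi_n\varphi_l\rangle,\qquad G_N=(G_{kl})_{0\le k,l<N}.
\]
As all $\theta_i\to\infty$, we have $G_N\to I$.

\emph{Step 1: signs of two determinants.} Fix $i$. Cutting the product at $\bar\chi_i$, we write $G_{kl}=\int_{-\infty}^{\theta_i}f_k\tilde f_l$, with functions $f_k,\tilde f_l$ which do not depend on $\theta_i$. By Andr\'eief's identity, the total positivity of $m_\sigma$ and the Vandermonde formula, $\det[f_{k-1}(\xi_j)]$ and $\det[\tilde f_{k-1}(\xi_j)]$ are positive for increasing tuples $\xi$ of any length. Hence $\det G_N>0$.

Put $\Gamma_N=G_N^{-1}$, $p=(f_k(\theta_i))_k$ and $q=(\tilde f_k(\theta_i))_k$, where the vectors are truncated to the required length. Then $\partial_{\theta_i}G_N=pq^{\mathsf T}$. If we replace the last column of $G_N$ by $p$, the determinant becomes
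\[
\int_{\xi_1<\dots<\xi_{N-1}<\xi_N=\theta_i}\det[f_{k-1}(\xi_j)]_{j,k=1}^N\,\det[\tilde f_{k-1}(\xi_j)]_{j,k=1}^{N-1}\,\rd\xi_1\cdots\rd\xi_{N-1}\ge0 .
\]
By Cramer's rule, the last entry of $\Gamma_Np$ is nonnegative. The same holds for $q^{\mathsf T}\Gamma_N$.

\emph{Step 2: induction on $N$.} We claim that all entries of $\Gamma_Np$ are nonnegative, for all $i$ and $\theta$. For $N=1$ this is Step 1. Assume it for $N$, and let
\[
z=\left(-\Gamma_N(G_{kN})_{k<N},\,1\right)\in\R^{N+1}.
\]
This vector spans the kernel of the first $N$ rows of $G_{N+1}$. It equals the last column of $\Gamma_{N+1}$ multiplied by $\det G_{N+1}/\det G_N$, so $q^{\mathsf T}z\ge0$ by Step 1. Differentiating the definition of $z$, we find
\[
\partial_{\theta_i}z=-(q^{\mathsf T}z)\,(\Gamma_Np,\,0)\le0
\]
for every $i$. Since $z\to(0,\dots,0,1)$ as all $\theta_i\to\infty$, it follows that $z\ge0$. Now $\Gamma_{N+1}p-(\Gamma_Np,0)$ lies in the kernel of the first $N$ rows, so it is a multiple of $z$. The factor is its last entry, which is nonnegative by Step 1. This proves the claim.

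By symmetry $q^{\mathsf T}\Gamma_N\ge0$ as well. Thus $\partial_{\theta_i}\Gamma_N=-(\Gamma_Np)(q^{\mathsf T}\Gamma_N)\le0$. So every entry of $\Gamma_N-I$ is nonnegative and nonincreasing in each $\theta_i$.

\emph{Step 3: the edge limit.} Take $\sigma_i=N^{-1/3}s_i$ and $\theta_i=2\sqrt N+N^{-1/6}b_i$. Write $k=N-N^{1/3}u$ and $\hat\xi=2\sqrt N+N^{-1/6}\xi$. The Plancherel--Rotach asymptotics and Mehler's formula give
\[
N^{1/12}\varphi_k(\hat\xi)\to\Ai(\xi+u),\qquad N^{-1/6}e^{N^{2/3}s}m_{N^{-1/3}s}(\hat\xi,\hat\xi')\to\mathcal A_s(\xi,\xi').
\]
For any $A>0$, the first quantity is at most $C_Ae^{-A(\xi+u)}$ in absolute value when $0\le k<N$ and $\xi\ge-A$, by the uniform bounds on Hermite functions \cite{AW}. The second is bounded for $\xi,\xi'\ge-A$. Expanding each $\bar\chi_i=1-\chi_{\theta_i}$ expresses $I-G_N$ as a sum of the same form as \eqref{eq:Airyframe}. By dominated convergence, the step function $N^{1/3}(I-G_N)_{kl}$ converges to \eqref{eq:Airyframe} pointwise, with an exponentially decaying majorant. Hence the Fredholm determinants converge, and the operators converge in Hilbert--Schmidt norm. The limiting determinant is nonzero, so the resolvents $N^{1/3}(\Gamma_N-I)$ also converge in Hilbert--Schmidt norm. The inequalities of Step 2 pass to the limit almost everywhere, and then everywhere by continuity.
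\end{proof}

The same approximation gives a monotonicity property of the parabolic Airy process $\fP(y)=\cL(y,0;0,1)$. Properties of this kind are familiar from \cite{CH,GH}.

\begin{lm}\label{lm:MTP}
Let $E=\bigcap_{j=1}^n\{\fP(z_j)\le c_j\}$, and let $E'$ be a barrier event for $\fP$. Then for every $i$,
\[
\prob(E'\mid E)\ge\prob(E'\mid\fP(z_i)\le c_i).
\]
\end{lm}

\begin{proof}
A nonnegative function $\Phi$ is called MTP$_2$ if $\Phi(c\wedge c')\Phi(c\vee c')\ge\Phi(c)\Phi(c')$. This class is closed under products, pointwise limits and integration of variables \cite{KR}. It contains all nonnegative functions of one variable, and all log-concave functions of a difference of two variables.

A Brownian Karlin--McGregor determinant, restricted to ordered tuples, is a limit of integrals of such products: impose the ordering of the paths on finer and finer time grids. So it is MTP$_2$. By Andr\'eief's identity, $\det G_N$ is an integral of a product of such determinants, Vandermonde determinants, functions of one variable and indicators $\mathbf 1_{\xi\le\theta_i}$. Hence $\det G_N$ is MTP$_2$ in $\theta$. By Step 3, every joint distribution function $\Phi$ of $\fP$ is MTP$_2$, also when some arguments equal $+\infty$.

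If $E'$ involves finitely many points, apply this to the barriers $c$ of $E$ and $c'$ of $E'\cap\{\fP(z_i)\le c_i\}$, and note that $\Phi(c\vee c')\le\prob(\fP(z_i)\le c_i)$. The general case follows by continuity of $\fP$.
\end{proof}

\subsection{Some inequalities}

Integrating \eqref{eq:Lax} over $[r,\infty)$ gives
\begin{equation}\label{eq:transport}
\rho_v-\tfrac12\rho_r=\int_r^\infty|\kappa'(r')|\rho(r',v)\,\rd r'+\mathcal E(r,v),\qquad\mathcal E=-\frac12\int_r^\infty\rho_x\,\rd r'.
\end{equation}
For $v\ge0$, Proposition \ref{prop:positive} gives $\rho\ge0$, $\rho_r\le0$ and $|\sum_is_i\partial_{b_i}\rho|\le-S\rho_r$. Hence, by \eqref{eq:shear},
\begin{equation}\label{eq:error}
-S\rho-\frac v2\int_r^\infty\rho(r',v)\,\rd r'\le\mathcal E\le S\rho .
\end{equation}
We introduce the Volterra operator
\[
\mathcal V\phi(r,v)=\int_0^v\int_r^\infty|\kappa'(r')|\phi(r',v')\,\rd r'\,\rd v'.
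\]
It sends $\kappa(r)^iv^j$ to $\kappa(r)^{i+1}v^{j+1}/((i+1)(j+1))$. Therefore
\begin{equation}\label{eq:Neumann}
\sum_{j\ge0}\mathcal V^j1\le e^{2\sqrt{\kappa(r)v}},\qquad\rho^*(r,v):=\sum_{j\ge0}\mathcal V^j\kappa=\kappa(r)\cB(0,\kappa(r)v).
\end{equation}
The function $\rho^*(r,\cdot)$ depends on $\kappa(\cdot)$ only through its value at $r$. This is the reason for the universality.

\begin{lm}\label{lm:real}
For $r\in\R$ and $u,v\ge0$,
\[
0\le R_r(u,v)\le\kappa(r)\exp\left(S(u+v)+3\sqrt{\kappa(r)u}+3\sqrt{\kappa(r)v}\right).
\]
\end{lm}

\begin{proof}
By \eqref{eq:transport}, \eqref{eq:error} and $\rho_r\le0$, the function $\tilde\rho=e^{-Sv}\rho$ satisfies $\tilde\rho\le\kappa+\mathcal V\tilde\rho$. Iterating gives
\[
R_r(0,v)\le e^{Sv}\rho^*(r,v)\le\kappa(r)e^{Sv+2\sqrt{\kappa(r)v}}.
\]
Reflecting $\fg$ transposes the kernel, so the same bound holds for $R_r(v,0)$. By \eqref{eq:Riccati} and $\partial_rR_r\le0$, for $u\le v$ we have
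\[
R_r(u,v)\le R_r(0,v-u)+\int_0^uR_r(u-w,0)R_r(0,v-w)\,\rd w .
\]
Now use $1+\kappa u\le e^{\sqrt{\kappa u}}$. The case $u\ge v$ is symmetric.
\end{proof}

\begin{lm}\label{lm:complex}
For all $u,v\in\mathbb C$,
\[
\log|R^{[S^4]}(u,v)|\le C+C(\log S)\left(|u|^{1/2}+|v|^{1/2}\right)+CS^{-6}\left(|u|^{3/2}+|v|^{3/2}\right).
\]
In particular, $\|R^{[\lambda]}\|\le C_{c_0}$ for $\lambda\ge c_0S^{9/2}$.
\end{lm}

\begin{proof}
Insert Lemmas \ref{lm:crude} and \ref{lm:real} into \eqref{eq:RKRK}. Since $\int_0^\infty e^{Sw+CS^2\sqrt w-cw^{3/2}}\rd w\le e^{CS^3}$, we get
\begin{equation}\label{eq:crudeR}
\log|R^{[S^4]}(u,v)|\le CS^3+CS^{-6}\left(|u|^{3/2}+|v|^{3/2}\right).
\end{equation}
This proves the claim when $|u|\vee|v|\ge S^6$.

On the slit disc $\Omega=\{|u|<S^6\}\setminus[0,\infty)$, consider the harmonic function $\Upsilon(u)=\Re[w\log(eS^3/w)]$, where $w=\sqrt{-u}=|u|^{1/2}e^{\ii\phi}$ and $|\phi|<\pi/2$. It equals $|u|^{1/2}(\cos\phi\,\log(eS^3|u|^{-1/2})+\phi\sin\phi)$. Since $\cos\phi+\phi\sin\phi\ge1$,
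\[
|u|^{1/2}\le\Upsilon(u)\le1+C|u|^{1/2}\log S .
\]
For $u,v\in\partial\Omega$ we have $\log|R^{[S^4]}(u,v)|\le C+C\Upsilon(u)+C\Upsilon(v)$. This follows from Lemma \ref{lm:real} when both points are on the slit, and from \eqref{eq:crudeR} otherwise. The maximum principle, applied in one variable at a time, extends the inequality to $\overline\Omega\times\overline\Omega$.
\end{proof}

A bound on the resolvent yields a conditional modulus of continuity.

\begin{lm}\label{lm:chain}
Let $\lambda\ge S^4$, and suppose that $\|R^{[\lambda]}\|\le M_0$ for every initial condition in $\cC(4S)$. Then for $\fg\in\cC(S)$, $0<w\le1\wedge d\lambda^{-2}$ and $\delta>0$,
\[
\prob\Big(\sup_{|x|\le w}\fh(x,1)>\delta\ \Big|\ \fh(0,1)\le0\Big)\le C_{M_0,d}\,e^{-\delta^2/(500w)}.
\]
\end{lm}

\begin{proof}
We may assume that $\delta^2\ge w$. For $j\ge0$ put
\[
\Lambda_j=2^{-j}w\mathbb Z\cap[-w,w],\qquad\delta_j=2^{-j/4}\delta/7,\qquad a_j=\delta_0+\dots+\delta_j<\delta,
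\]
and put $\Lambda_{-1}=\{0\}$, $a_{-1}=0$. Assign to each $x\in\Lambda_j\setminus\Lambda_{j-1}$ a point $x'\in\Lambda_{j-1}$ at distance $2^{-j}w$. If $\fh(0,1)\le0$ and the supremum exceeds $\delta$, then $\fh(x',1)\le a_{j-1}$ and $\fh(x,1)>a_j$ for one of these pairs. By \eqref{eq:Lip}, $F(1,x',a_{j-1})\le e^{CS^5w+CS^4\delta}F(1,0,0)$. Recenter at $(1,x',a_{j-1})$, and apply Proposition \ref{prop:conditional} and \eqref{eq:twopoint}. The conditional probability is at most
\[
C_{M_0,d}\,e^{CS^4\delta}\sum_{j\ge0}2^{j+1}e^{-2^{j/2}\delta^2/(245w)}\le C_{M_0,d}\,e^{CS^4\delta-\delta^2/(245w)}.
\]
Finally, $CS^4\delta\le\delta^2/(500w)+C'S^8w$, and $S^8w\le d$.
\end{proof}

\subsection{Slow variation of $\kappa$}

\begin{lm}\label{lm:time}
If $r\ge-2$ and $t,t'\in[1-S^{-10},1+S^{-10}]$, then $|\ell(t,0,r)-\ell(t',0,r)|\le CS^{-1/4}$.
\end{lm}

\begin{proof}
By scaling, $F(t,0,r)$ is the probability of $E=\bigcap_i\{\fP(z_i)\le c_i\}$, where
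\[
z_i=t^{-2/3}y_i\in[-2S,2S],\qquad c_i=t^{-1/3}(r-g_i)\ge-4S^2.
\]
Let $\delta=S^{-17/4}$. In the same way, $F(t',0,r+3\delta)$ is the probability of $E'=\bigcap_i\{\fP(z_i')\le c_i'\}$, where $|z_i'-z_i|\le2S^{-9}$ and $c_i'\ge(c_i+\delta)\wedge S^2$.

Divide $[-2S,2S]$ into at most $CS^{10}$ cells of length at most $S^{-9}$. In each cell which contains some $z_i$, select one with the smallest $c_i$. The event $E'$ occurs if $\sup_\R\fP\le S^2$ and, for each selected $i$, $\fP\le c_i+\delta$ within distance $3S^{-9}$ of $z_i$.

By (F2) and (F3), the first condition fails with probability at most $Ce^{-cS^3}$ given $E$. For the others, Lemma \ref{lm:MTP} allows us to replace the conditioning on $E$ by conditioning on $\fP(z_i)\le c_i$. The process $\fP(z_i+\cdot)-c_i$ is distributed as the KPZ fixed point at time $1$ started from a single narrow wedge in $\cC(2S)$. By Lemma \ref{lm:complex}, we can apply Lemma \ref{lm:chain} with $\lambda=S^{9/2}$ and $w=3S^{-9}$. So each of these conditions fails with probability at most $Ce^{-c\sqrt S}$ given $E$.

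Thus $\prob(E'\mid E)\ge1-S^{-1}$. By \eqref{eq:Lip}, $\ell(t',0,r)\ge\ell(t,0,r)-2S^{-1}-CS^4\delta$. Now exchange $t$ and $t'$.
\end{proof}

\begin{lm}\label{lm:slow}
For $r\ge-1$ we have $0\le\kappa(r)-\kappa(r+S^{-3})\le CS^{7/2}$.
\end{lm}

\begin{proof}
Let $\phi(t,x,r')=\phi_1(t)\phi_2(x)\phi_3(r')$, where the $\phi_i$ are probability densities obtained by rescaling a fixed smooth bump function to the intervals
\[
|t-1|\le S^{-10},\qquad|x|\le S^{-5},\qquad|r'-r|\le2S^{-3}.
\]
We may assume that $\phi_3\ge cS^3$ on $[r,r+S^{-3}]$. On the support of $\phi$, Lemma \ref{lm:time} and \eqref{eq:Lip} give
\[
\ell(t,x,r')=\ell(1,0,r')+O(1),\qquad\ell(1,0,r')=\ell(1,0,r)+O(S).
\]
Multiply \eqref{eq:KP} by $\phi$ and integrate by parts. Constants integrate to zero against $\phi_{rrrr}$, and functions of $r'$ alone integrate to zero against $\phi_{xx}$ and $\phi_{rt}$. Hence
\[
\int\ell_{rr}^2\,\phi\le C\left(S\cdot S^{12}+S^{10}+S^3\cdot S^{10}\right)\le CS^{13}.
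\]
By the Cauchy--Schwarz inequality,
\[
\int|\kappa'|\phi_3=-\int\ell\,\phi_{rr}+O(S^6)=-\int\ell_{rr}\,\phi+O(S^6)\le CS^{13/2}.
\]
The lower bound on $\phi_3$ completes the proof.
\end{proof}

\subsection{Asymptotic analysis}

We now prove Proposition \ref{prop:main}. The bound on $\kappa$ is contained in \eqref{eq:Lip}. Set $\lambda=S^4$, $k=\kappa(0)/\lambda$ and $Y=(\log S)^{3/2}$. Note that $e^{C\sqrt Y}=S^{o(1)}$.

\emph{Step 1: one argument equal to zero.} Let $r\ge-1$ and $0\le v\le2Y/\lambda$. By Lemma \ref{lm:real}, both $\rho$ and $\rho^*$ are at most $S^{o(1)}\kappa(r)$. Since $\int_r^\infty\kappa=-\ell(1,0,r)\le CS^6$, the bounds \eqref{eq:error} give $|\mathcal E|\le S^{5+o(1)}$. Integrate \eqref{eq:transport} along the characteristic $r(w)=r+(v-w)/2$:
\[
\rho(r,v)=\kappa(r+v/2)+\int_0^v\left(\int_{r(w)}^\infty|\kappa'(r')|\rho(r',w)\,\rd r'+\mathcal E(r(w),w)\right)\rd w .
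\]
By Lemma \ref{lm:slow}, $\int_r^{r+v/2}|\kappa'|\le CS^{7/2}$. Hence $|\rho-\kappa-\mathcal V\rho|\le S^{7/2+o(1)}$, uniformly in this range of $r$ and $v$. By \eqref{eq:Neumann},
\begin{equation}\label{eq:step1}
|R_r(0,v)-\kappa(r)\cB(0,\kappa(r)v)|\le S^{7/2+o(1)}.
\end{equation}
The same holds for $R_r(v,0)$ by reflection. For $|r|\le Y/\lambda$, Lemma \ref{lm:slow} allows us to replace $\kappa(r)$ by $\kappa(0)$ in \eqref{eq:step1}.

\emph{Step 2: real arguments.} Define
\[
\mathsf R_\sigma(u,v)=(R_{\sigma/\lambda})^{[\lambda]}(u-\sigma,v-\sigma),\qquad\mathsf B_\sigma(u,v)=k\cB(k(u-\sigma),k(v-\sigma)).
\]
The series \eqref{eq:Bessel} shows that $(\partial_u+\partial_v)\cB=\cB(u,0)\cB(0,v)$. By this and \eqref{eq:Riccati}, both families solve
\begin{equation}\label{eq:flow}
\partial_\sigma X_\sigma(u,v)=-X_\sigma(u,\sigma)X_\sigma(\sigma,v).
\end{equation}
For $u,v\in[-Y,Y]$ it follows that
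\[
X_{-Y}(u,v)=X_{u\wedge v}(u,v)+\int_{-Y}^{u\wedge v}X_\sigma(u,\sigma)X_\sigma(\sigma,v)\,\rd\sigma .
\]
Step 1 applies to every factor on the right. Thus $|\mathsf R_{-Y}-\mathsf B_{-Y}|\le S^{-1/2+o(1)}$ on $[-Y,Y]^2$, and both kernels are bounded there by $S^{o(1)}$.

Next, \eqref{eq:flow} implies that $W_\sigma=X_\sigma+X_{-Y}\mathbf 1_{(-Y,\sigma)}X_\sigma-X_{-Y}$ satisfies
\[
\partial_\sigma W_\sigma(u,v)=-W_\sigma(u,\sigma)X_\sigma(\sigma,v),\qquad W_{-Y}=0.
\]
So $W_0=0$ by Gronwall's inequality. With $\chi=\mathbf 1_{(-Y,0)}$, this gives
\[
X_0=X_{-Y}-X_{-Y}\chi(I+\chi X_{-Y}\chi)^{-1}\chi X_{-Y}
\]
whenever the inverse exists. By \eqref{eq:Bessel}, $\mathsf B_{-Y}$ is positive semidefinite, so for $X=\mathsf B$ the inverse has norm at most $1$. By perturbation, for $X=\mathsf R$ it exists and has norm at most $2$. We conclude that $\Delta=\mathsf R_0-\mathsf B_0$ satisfies $|\Delta|\le S^{-1/2+o(1)}$ on $[-Y,Y]^2$.

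\emph{Step 3: complex arguments.} For $|u|,|v|\le Y$, Lemma \ref{lm:complex} gives $\log|\Delta(u,v)|\le C\sqrt Y\log S$. In the upper or lower half of the disc $\{|u|<Y\}$, the harmonic measure of the arc seen from $u$ is at most $C|u|/Y$. Applying the two-constants theorem in each variable, we get
\[
\log|\Delta(u,v)|\le\left(-\tfrac12+o(1)\right)\log S+C(\log S)^{1/4}(|u|+|v|)\le-\tfrac13\log S+|u|^{3/2}+|v|^{3/2}.
\]
The last step uses Young's inequality, whose error $C(\log S)^{3/4}$ is $o(\log S)$.

If instead $z=|u|\vee|v|\ge Y$, then $\log S\le z^{2/3}$, and Lemma \ref{lm:complex} directly gives $\log|\Delta|\le-\log S+Cz^{3/2}$. This proves Proposition \ref{prop:main}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:thm}

\subsection{Finitely many narrow wedges and proof of Proposition \ref{prop:consistency}}\label{sec:finite}

Fix $c_0>0$, and consider any sequence of initial conditions $\fg\in\cC(S)$ with $S\to\infty$ and $\kappa\ge c_0S^4$. The narrow wedges $\fg(0)=S^2$ are an example, for small $c_0$. In this subsection constants may depend on $c_0$. Put
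\[
\HH(\alpha,\tau)=\kappa\,\fh(\alpha\kappa^{-2},1+\tau\kappa^{-3}),\qquad\mu=\prob/F(1,0,0).
\]
We prove Proposition \ref{prop:consistency} together with the following weak convergence of finite measures: for all $p\in\R^2$ and $\beta\in\R$,
\begin{equation}\label{eq:goal}
\mu(\HH\in\cdot\,,\ \HH(p)\le\beta)\to\bQ(H\in\cdot\,,\ H(p)\le\beta).
\end{equation}

\emph{Step 1: one-point and two-point estimates.} By \eqref{eq:Lip} and Lemmas \ref{lm:time} and \ref{lm:slow}, for fixed $p$ and $a$,
\begin{equation}\label{eq:onepoint}
\mu(\HH(p)\le a)\to e^a.
\end{equation}
Since $\ell$ is concave in $r$, it follows that
\begin{equation}\label{eq:samekappa}
\ell_r(1+\tau\kappa^{-3},\alpha\kappa^{-2},a\kappa^{-1})=(1+o(1))\kappa .
\end{equation}
Fix $\tau$ and write $f=\HH(\cdot,\tau)$. For large $S$, and for all $|\alpha|\le\kappa^2$ and $a\ge-S$, Lemma \ref{lm:time}, \eqref{eq:Lip} and concavity give
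\begin{equation}\label{eq:onebound}
\mu(f(\alpha)\le a)\le2e^{a+|\alpha|}.
\end{equation}
By Proposition \ref{prop:main}, the hypothesis of Lemma \ref{lm:chain} holds with $\lambda=S^4$ and an absolute constant $M_0$. Recentering, we obtain in the same range of $\alpha$ and $a$, and for $0<w\le d$ and $\delta>0$,
\begin{equation}\label{eq:supbound}
\mu\Big(f(\alpha)\le a,\ \sup_{|\alpha'-\alpha|\le w}f(\alpha')>a+\delta\Big)\le C_d\,e^{a+|\alpha|-\delta^2/(500w)}.
\end{equation}
In Steps 2 and 3 we fix $b$, and let $\mu_b$ be the restriction of $\mu$ to $\{f(0)\le b\}$.

\emph{Step 2: growth.} We claim that for every $\epsilon>0$,
\begin{equation}\label{eq:growth}
\lim_{\Lambda\to\infty}\limsup_{S\to\infty}\mu_b\Big(\sup_\alpha\,(f(\alpha)-2\epsilon\alpha^2)>\Lambda\Big)=0.
\end{equation}
Let $d=375/\epsilon$ and $a_j=\epsilon(jd+\Lambda)^2$, with $\Lambda$ so large that $a_0\ge b$ and $a_j\ge jd$ for all $j\ge0$. Then $(a_{j+1}-a_j)^2/(500d)\ge3a_j$. Apply \eqref{eq:supbound} with $\alpha=\pm jd$, $a=a_j$, $\delta=a_{j+1}-a_j$ and $w=d$. Outside a set of $\mu_b$-measure at most $2C_d\sum_je^{-a_j}$, we get
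\[
f(\alpha)\le\epsilon(|\alpha|+d+\Lambda)^2\qquad\text{for }|\alpha|\le\kappa^2.
\]
The sum tends to $0$ as $\Lambda\to\infty$. For $|\alpha|>\kappa^2$ it suffices to have $\sup_\R f\le2\kappa S^2$. This barrier event has probability tending to $1$ by (F1). By (F3), the same is true given $f(0)\le b$. This proves \eqref{eq:growth}.

\emph{Step 3: convergence at a fixed time.} Fix a compact interval containing $0$, and a level $A$. Let $f^*=(f\wedge A)\vee(-S)$. Summing \eqref{eq:supbound} over $a\in\delta\mathbb Z\cap[-S,A]$ gives, for $\alpha,\alpha'$ in the interval,
\[
\mu(|f^*(\alpha)-f^*(\alpha')|>2\delta)\le C(1+\delta^{-1})e^{-\delta^2/(500|\alpha-\alpha'|)},
\]
where $C$ depends on $A$ and on the interval. The fourth moment of the increment is therefore at most $C|\alpha-\alpha'|^{3/2}$. By Kolmogorov's criterion and \eqref{eq:onepoint}, $f^*$ is tight under $\mu_b$. In particular the lower cutoff is reached only on a set of vanishing measure. By \eqref{eq:growth}, the upper cutoff can be removed by taking $A$ large. So $f$ is tight in $C(\R)$ under $\mu_b$.

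Now recenter at $(1+\tau\kappa^{-3},0,b/\kappa)$. By \eqref{eq:samekappa}, Propositions \ref{prop:main} and \ref{prop:conditional}, and Lemma \ref{lm:D}, the distribution functions of $f-b$ given $f(0)\le b$ converge to $\rD[\cB]$ at nonzero points. These determine the law of a continuous process. Hence $\fB$ exists, and
\begin{equation}\label{eq:fixedtime}
\mu_b(f\in\cdot)\to e^b\,\mathrm{Law}(b+\fB).
\end{equation}
The growth bound on $\fB$ follows from \eqref{eq:growth}. By \eqref{eq:onepoint}, $\fB(0)$ has no atoms, so the limits in \eqref{eq:fixedtime} are consistent in $b$. This proves parts (a) and (b) of Proposition \ref{prop:consistency}. Note that the limit does not depend on $\tau$.

\emph{Step 4: convergence in space and time.} Fix $s$ smaller than the time coordinate of $p$. For $\tau>s$,
\[
\HH(\alpha,\tau)=\sup_y\{\HH(y,s)+\cL'(y,s;\alpha,\tau)\},
\]
where $\cL'$ is the rescaled landscape. It has the law of $\cL$, and its part after time $s$ is independent of $\HH(\cdot,s)$. Let $(\alpha,\tau)$ range over a compact set. By (F1), tightness, and \eqref{eq:growth} with small $\epsilon$, the supremum can be restricted to a bounded set of $y$, outside a subset of $\{\HH(0,s)\le b\}$ of arbitrarily small measure. By \eqref{eq:fixedtime} and the continuous mapping theorem, the law of $\HH$ on $\{\tau>s\}$ under $\mu(\,\cdot\,;\HH(0,s)\le b)$ converges to the part of $\bQ_s$ that comes from $\{f(0)\le b\}$.

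We can remove the restriction at time $s$. For a positive integer $b$, independence and \eqref{eq:onebound} give
\[
\mu(\HH(0,s)>b,\ \HH(p)\le\beta)\le\sum_{j\ge b}2e^{j+1}\,\prob(\cL(0,s;p)\le\beta-j).
\]
By the cubic lower tail in (F2), the right side tends to $0$ as $b\to\infty$. The same bound holds under $\bq\otimes\prob$. Thus $\bQ_s(H(p)\le\beta)$ is finite. It is proportional to $e^\beta$, so $\bQ_s(H(p)=\beta)=0$. It follows that, on $\{\tau>s\}$,
\[
\mu(\HH\in\cdot\,,\ \HH(p)\le\beta)\to\bQ_s(H\in\cdot\,,\ H(p)\le\beta).
\]
The left side does not depend on $s$, so the measures $\bQ_s$ are consistent. Kolmogorov's extension theorem, applied on each set $\{H(0,0)\le\beta\}$, yields a unique measure $\bQ$, and \eqref{eq:goal} holds. Comparing \eqref{eq:goal} with \eqref{eq:onepoint} and \eqref{eq:fixedtime} gives the remaining statements of Proposition \ref{prop:consistency}(c).\qed

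\subsection{Proof of Theorem \ref{thm:main} (a)}

We prove that for every $\beta\in\R$,
\begin{equation}\label{eq:general}
\frac{\prob(\HH_L\in\cdot\,,\ \HH_L(0,0)\le\beta)}{F(-L)}\to\bQ(H\in\cdot\,,\ H(0,0)\le\beta).
\end{equation}
Part (a) is the case $\beta=0$.

\emph{Deterministic initial conditions.} Enlarge $A$ so that $\fh_0(y_0)\ge-A$ for some $|y_0|\le A$. Choose $\epsilon\in(0,\frac12)$ with $\gamma(1+\epsilon)<1$, and let $U=[-1,1]\times[1-\epsilon,1+\epsilon]$. Put $S=C_\gamma\sqrt L$, with a large constant $C_\gamma$. For large $L$ we have $\fh_0+L\le S^2$ on $[-S,S]$. By (F1), the barrier event
\[
G_1=\{\fh_0(y)+\cL(y,0;x,t)\le-2L\text{ for all }|y|>S,\ (x,t)\in U\}
\]
has probability tending to $1$.

Cut $[-S,S]$ into short closed intervals, and choose a maximum point of $\fh_0$ in each. Let $\fg\in\cC(S)$ be the restriction of $\fh_0+L$ to these points and $y_0$. Let $\tilde\fh$ be the KPZ fixed point started from $\fg$, in the same landscape. The landscape is uniformly continuous on compact sets. So if the intervals are short enough, there is an event $G_2$ of probability at least $1-e^{-L^4}$ such that, on $G_1\cap G_2$,
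\begin{equation}\label{eq:sandwich}
\tilde\fh\le\fh+L\le(\tilde\fh+L^{-3})\vee(-L)\qquad\text{on }U.
\end{equation}
The first inequality holds always.

Let $\kappa$ be the number associated with $\fg$. Using the point $y_0$ and (F2), we get $\prob(\tilde\fh(0,1)\le0)\le e^{-cL^3}$. On the other hand, $\prob(\tilde\fh(0,1)\le2L)\ge F(L)\ge\frac12$. Concavity and \eqref{eq:Lip} give $cL^2\le\kappa\le C'_\gamma L^2$. Thus \eqref{eq:goal} applies to $\tilde\fh$.

The barrier event $\{\tilde\fh(0,1)\le\beta/\kappa\}$ has probability at least $e^{-CS^6}$. Given this event, $G_1$ has probability tending to $1$ by (F3), and so does $G_2$, since $S^6=o(L^4)$. Also $\kappa L^{-3}\to0$. By \eqref{eq:sandwich}, we obtain $F(-L)>0$ and \eqref{eq:general} with $\kappa$ in place of $\kappa_L$. In particular $F(-L+\beta/\kappa)/F(-L)\to e^\beta$ for all $\beta$. Since $\log F$ is concave, this forces $\kappa_L/\kappa\to1$, and \eqref{eq:general} follows.

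The argument is unchanged if $\fh_0$ depends on $L$ while $A$ and $\gamma$ stay fixed. So the convergence is uniform over such initial conditions. The asymptotic bounds on $\kappa_L/L^2$ depend only on $\gamma$.

\emph{Brownian initial conditions.} Let $G=\{\fh_0(y)\le A_L+y^2/2\text{ for all }y\}$, where $A_L\to\infty$ so slowly that the preceding convergence is still uniform over $\fh_0\in G$. Here we use $\fh_0(0)=0$. By (F3), $\prob(G\mid\fh(0,1)\le r)\ge\prob(G)\to1$ for all $r$.

Let $kL^2$ be the value of $\kappa_L$ for the realized profile $\fh_0$, and let $\nu_L$ be the law of $k$ given $G\cap\{\fh(0,1)\le-L\}$. These laws are supported in a fixed compact subset of $(0,\infty)$. Averaging over $\fh_0$ gives, locally uniformly in $a$,
\[
\frac{F(-L+aL^{-2})}{F(-L)}=\int e^{ak}\,\nu_L(\rd k)+o(1).
\]
The left side is log-concave in $a$, by (F3). Multiplying the cases $a=1$ and $a=-1$, we get
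\[
\iint\cosh(k-k')\,\nu_L(\rd k)\nu_L(\rd k')\le1+o(1).
\]
So the variance of $\nu_L$ tends to $0$. By concavity, $\kappa_L/L^2$ differs from the mean of $\nu_L$ by $o(1)$. Averaging the deterministic form of \eqref{eq:general} over $\fh_0$ now gives \eqref{eq:general}.\qed

\subsection{Proof of Theorem \ref{thm:main} (b)}

Let $p_1,\dots,p_m\in\R^2$ be different from $(0,0)$. Let $(\beta_1,\dots,\beta_m)$ be a continuity point of the joint distribution function of the variables $\cH_0(p_i)$. By \eqref{eq:general} and \eqref{eq:product}, for every $a\in\R$,
\[
\Psi_L(a):=\frac{\prob(\HH_L(0,0)\le a,\ \HH_L(p_i)\le\beta_i\ \forall i)}{F(-L)}\to\Psi(a):=\int_{-\infty}^ae^b\,\prob(\cH_0(p_i)\le\beta_i-b\ \forall i)\,\rd b .
\]
The function $\Psi$ is positive, and it is differentiable at $0$. The functions $\Psi_L$ are log-concave by (F3). Hence their right derivatives at $0$ converge to
\[
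\Psi'(0)=\prob(\cH_0(p_i)\le\beta_i\ \forall i).
\]
By the definition of $\kappa_L$, the right derivative of $a\mapsto\prob(\HH_L(0,0)\le a)/F(-L)$ at $0$ is $1$. So the right derivative of $\Psi_L$ at $0$ is exactly $\prob(\HH_L(p_i)\le\beta_i\ \forall i\mid\fh(0,1)=-L)$.\qed

\section{Proof of Proposition \ref{prop:large}}\label{sec:large}

By definition, $\prob(\cH(\alpha,0)\le a)=\rD[\cB](\alpha;a)$. This is even in $\alpha$, because $\cB$ is symmetric, so we take $\alpha>0$. For $s\ge0$ and $\Re w>0$,
\[
I_0(2\sqrt{su})=\oint e^{uz+s/z}\frac{\rd z}{2\pi\ii z},\qquad\int_{-\infty}^0I_0(2\sqrt{sv})e^{wv}\,\rd v=\frac{e^{-s/w}}{w}.
\]
Insert these into \eqref{eq:Bessel}, write $p_\alpha$ as a Fourier integral, and integrate over $s$. We get
\[
(T_{-\alpha}\otimes T_\alpha)\cB(u,v)=\oint\frac{\rd z}{2\pi\ii}\int\frac{\rd w}{2\pi\ii}\,e^{-\alpha z^2+uz+\alpha w^2-vw}\,\frac{e^{1/z-1/w}-1}{w-z}.
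\]
Here $z$ runs over a circle about $0$, and $w$ over a vertical line to the right of it. The term $-1$ contributes nothing, by Cauchy's theorem in $z$.

Put $N=\alpha^{1/3}$, $\epsilon=(3N)^{-1/3}$ and $\psi(z)=-z^2+3z-3+1/z=-(z-1)^3/z$. Substitute
\[
u=3\alpha^{2/3}+3^{1/3}\alpha^{4/9}U,\qquad v=3\alpha^{2/3}+3^{1/3}\alpha^{4/9}V,
\]
and replace $z,w$ by $z/N,w/N$. After a conjugation, the kernel in the variables $U,V$ is
\[
\oint_{|z|=1-\epsilon}\frac{\rd z}{2\pi\ii}\int_{\Re w=1+\epsilon}\frac{\rd w}{2\pi\ii}\,\frac{e^{N\psi(z)+U(z-1)/\epsilon}}{e^{N\psi(w)+V(w-1)/\epsilon}}\,\frac1{\epsilon(w-z)}.
\]
With $a=1-\epsilon$, $b=1+\epsilon$ and $|\phi|\le\pi$, direct computation gives
\begin{align*}
\psi(a)-\Re\psi(ae^{\ii\phi})&=(1-\cos\phi)\left(3a+a^{-1}-2a^2(1+\cos\phi)\right)\ge c\epsilon\phi^2,\\
\Re\psi(b+\ii\eta)-\psi(b)&=\eta^2\left(1-\frac1{b(b^2+\eta^2)}\right)\ge c\epsilon\eta^2.
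\end{align*}
Write $z=1+\epsilon\zeta$ and $w=1+\epsilon\omega$. Since $N\epsilon^3=1/3$, the two bounds give a Gaussian majorant in $\zeta$ and $\omega$, uniformly in $\alpha$. Since $\Re\zeta\le-1$ and $\Re\omega=1$, the kernel is at most $Ce^{-U-V}$ for $U,V$ bounded below. It converges pointwise to
\[
\int_{\Re\zeta=-1}\frac{\rd\zeta}{2\pi\ii}\int_{\Re\omega=1}\frac{\rd\omega}{2\pi\ii}\,\frac{e^{\omega^3/3-V\omega}}{e^{\zeta^3/3-U\zeta}}\,\frac1{\omega-\zeta},
\]
which is the Airy kernel. The Fredholm determinants converge by Hadamard's inequality.\qed

\section{Proof of Proposition \ref{prop:properties}}\label{sec:properties}

Part (a) is \eqref{eq:product} restricted to $b\le0$. For (b), the law of $\cH(\cdot,0)$ is that of $\fB$, by Proposition \ref{prop:consistency}. The statement on positive times follows from the definition of $\bQ_{-1}$, together with the metric composition law and the independent increments of $\cL$.

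For (c), the measure $\bQ_s$ is a time translate of $\bQ_0$. By uniqueness, $\bQ$ is invariant under time translations. All of its fixed-time marginals equal $\bq$, so $\bq$ is invariant for the KPZ fixed point. For spatial translations, apply \eqref{eq:goal} to a sequence $\fg$, and also to the translated sequence $\fg(\cdot+\alpha\kappa^{-2})\in\cC(2S)$. By \eqref{eq:onepoint} and \eqref{eq:samekappa}, the normalizing constants of the two sequences agree up to factors $1+o(1)$. So the second limit is both $\bQ$ and its translate by $\alpha$. Reflecting $\fg$ gives reflection invariance in the same way.

Finally, let $p=(\alpha,\tau)$. Translation by $-p$, followed by a height shift, gives
\[
\bQ(H(0,0)\le0,\,H(p)\le\beta)=\bQ(H(-p)\le0,\,H(0,0)\le\beta)=e^\beta\,\bQ(H(-p)\le-\beta,\,H(0,0)\le0).
\]
This is (d).\qed

\end{document}
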